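\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PSLC}{\mathrm{PSL}(2,\mathbb{C})}
\newcommand{\SLC}{\mathrm{SL}(2,\mathbb{C})}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Faithfulness of discrete representations]{Faithfulness of discrete $\PSLC$-representations of surface groups and the $k$-simple loop conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a closed oriented surface of genus $g\ge 2$, we show that there is a number $k=k(g)$ such that every unfaithful $\PSLC$-representation with discrete torsion-free image kills an essential closed curve with at most $k$ self-intersections.
The same is true for homomorphisms to the fundamental group of an arbitrary orientable 3-manifold, which proves the $k$-simple loop conjecture in the orientable case.
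As a consequence, the simple loop conjecture holds after passing to a finite cover of the surface which depends only on $g$.
\end{abstract}

\maketitle

\section{Introduction}
Most explicit descriptions of $\PSLC$-representations of a surface group are built from simple closed curves.
This is so for the complex Fenchel--Nielsen coordinates of Tan \cite{Tan} and Kourouniotis \cite{Kou}.
It is also so for the eigenvalue and twist parameters of Kabaya \cite{Kab}, which give rational formulae for the matrices of a representation.
The points of greatest geometric interest are the discrete faithful representations.
In this paper we ask whether the faithfulness of a discrete representation can be seen on simple, or nearly simple, closed curves.

Let $S$ be a closed oriented surface of genus $g\ge 2$, and let $f:S\to M$ be a map to an oriented 3-manifold which is not injective on $\pi_1$.
The \emph{simple loop conjecture} \cite[Problem 3.96]{Kir} predicts that $f$ kills an essential simple closed curve.
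Gabai \cite{Gab} proved the corresponding statement for maps between surfaces.
The conjecture was proved by Hass \cite{Has} for Seifert manifolds, by Rubinstein and Wang \cite{RW} for graph manifolds, and by Zemke \cite{Zem} for Sol manifolds.
It is open for hyperbolic manifolds, that is, for discrete torsion-free representations into $\PSLC$.

The \emph{$k$-simple loop conjecture}, which is attributed to Hass (see \cite{RW}, \cite{Lou}), asks instead for a curve in the kernel with at most $k$ self-intersections, where $k$ depends only on $S$.
The point is that $k$ does not depend on $M$.
Neither conjecture survives if the target is allowed to be an arbitrary subgroup of $\SLC$.
For simple curves this was shown by Cooper and Manning \cite{CM} and Louder \cite{Lou} (see also Mann \cite{Man}), and Louder gave examples for every $k$.

We shall prove the $k$-simple loop conjecture for all oriented 3-manifolds.
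The precise statement is Theorem \ref{thm:main}, and its main case is Theorem \ref{thm:hyperbolic} on hyperbolic manifolds.
It follows that there is one finite cover $S'\to S$ in which every such $f$ kills a simple closed curve (Corollary \ref{cor:virtual}).
We do not prove the simple loop conjecture itself, which is the assertion $k=0$, and our argument gives no value for $k$.

The idea is to replace short geodesics by cusps, where covering spaces can be cut and pasted exactly.
Suppose first that the targets have no short geodesics, and take a sequence of maps whose kernels become more and more complicated.
The surface breaks into parts of bounded size, joined by long annuli in the cusps, and each part converges to a $\pi_1$-injective map.
We show that these limits can be assembled, so that the maps of the sequence are eventually $\pi_1$-injective.

In general we remove the union $L$ of the short geodesics from $M$.
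By the first step, every way of pushing $f$ off $L$ is $\pi_1$-injective in $M\setminus L$.
Two such surfaces which pass on opposite sides of a component of $L$ determine covering spaces which can be glued together.
Repeating this, we obtain a covering space of $M\setminus L$ whose fundamental group is that of the complement of a link in $S\times\mathbb{R}$.
When the link is filled in, a convex part of this space becomes a locally convex immersion into $M$, and so $f$ is $\pi_1$-injective.

Several ingredients come from earlier work.
The gluing rests on the least area surfaces of Freedman, Hass and Scott \cite{FHS}.
Our treatment of degenerate ends is a form of the covering theorem of Thurston and Canary \cite{Can96}.
Convexity was used by Cooper and Long \cite{CL} and by Baker and Cooper \cite{BC} to show that immersed surfaces survive Dehn filling.
Surfaces wrapped around a cusp appear in the work of Anderson and Canary \cite{AC}, and our covering spaces resemble the brick manifolds of Ohshika and Soma \cite{OS}.

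The sections are arranged in the following order.
In Section \ref{sec:basic}, we collect facts on surfaces in negatively curved 3-manifolds.
In Section \ref{sec:gluing}, we glue covering spaces.
Section \ref{sec:thick} treats targets without short geodesics, and Section \ref{sec:filling} treats hyperbolic targets.
In Section \ref{sec:general}, we pass to arbitrary 3-manifolds, and in the last section we return to $\PSLC$-representations.

\section{Basic facts on surfaces in 3-manifolds}
\label{sec:basic}

\subsection{Curves}
\label{subsec:curves}
All manifolds are oriented, so that an embedded surface in a 3-manifold has an upper side and a lower side.
From now on $S$ is a compact connected surface of negative Euler characteristic, possibly with boundary.
A \emph{multicurve} $P$ is a possibly empty union of disjoint, essential, non-peripheral and pairwise non-isotopic simple closed curves.
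We write $S\setminus P$ for the complement of an open regular neighborhood of $P$, and call its components \emph{subsurfaces}.

A map from a surface is \emph{faithful} if it is injective on the fundamental group of each component.
It is \emph{$k$-faithful} if it kills no homotopically non-trivial loop with at most $k$ double points.
The latter property is preserved by homeomorphisms of the surface and by restriction to subsurfaces.

The two boundary loops joined by an essential arc generate a free group of rank two.
If the arc is simple, their commutator is one of two curves in a pair of pants, so it has at most $k_0$ double points for a universal $k_0$.
Hence a $k_0$-faithful map has non-abelian image on every subsurface.
If it sends the boundary into a union of tori, it sends no essential simple arc to an arc homotopic into these tori.

\subsection{Ends}
A complete Riemannian 3-manifold $X$, together with a closed subset $X^0$ which is a submanifold with boundary, is \emph{admissible} if the following hold.
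\begin{itemize}
\item The sectional curvature lies in $[-2,-1/2]$.
\item $X$ is obtained from $X^0$ by attaching to each boundary component $T$ a \emph{cusp} $T\times[0,\infty)$ with metric $e^{-2t}ds^2+dt^2$, where $ds^2$ is flat.
\item The injectivity radius of $X$ has a positive lower bound on $X^0$.
\end{itemize}
A map $h:S\to X$ will mean a map of pairs $(S,\partial S)\to(X^0,\partial X^0)$, and homotopies are homotopies of pairs.
A \emph{parabolic curve} of $h$ is an essential non-peripheral simple closed curve whose image is homotopic into $\partial X^0$.

For a covering space $N$ of $X$, we let $N^0$ be the complement of the interiors of those lifted cusps which are not simply connected.
It differs from the preimage of $X^0$ only by collars attached to planes, so compact sets can be isotoped into that preimage.
If $h$ is faithful, $X_h$ is the covering space corresponding to $h_*\pi_1(S)$.

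\begin{theorem}[\cite{Bon}, {\cite[\S 4]{Can93}}, \cite{Bow10}]
\label{thm:tame}
If $\pi_1(N)$ is finitely generated, then $N^0$ is the union of a compact submanifold $K$ and of products $Y\times[0,\infty)$, one for each component $Y=Y\times\{0\}$ of the frontier of $K$.
If $N=X_h$, we can take $K=S\times[-1,1]$ with the product orientation, with $S\times\{0\}$ representing $h$.
Then $K\cap\partial N^0$ consists of $\partial S\times[-1,1]$ and of one annulus in $S\times\{\pm1\}$ around each parabolic curve.
\end{theorem}

We call the products \emph{ends}.
An end is \emph{degenerate} if the union of the closed geodesics of $N$ meets it in an unbounded set.
An end of $X_h$, or a parabolic curve of $h$, is of \emph{upper} or \emph{lower} type according as it lies on $S\times\{1\}$ or on $S\times\{-1\}$.

\subsection{Lipschitz surfaces}
A \emph{Lipschitz surface} is a $2$-Lipschitz map defined on the interior of a surface with a complete hyperbolic metric of finite area.
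Part (2) of the next lemma is Soma's form \cite{Som} of the shrinkwrapping of Calegari and Gabai \cite{CG}.
We recall the construction because our curvature is variable.

\begin{lemma}
\label{lem:lipschitz}
\begin{enumerate}
\item A $k_0$-faithful map $h:S\to X$ without parabolic curves is represented by a Lipschitz surface.
\item Let $Y\times[0,\infty)$ be an end of $N^0$, where $Y$ is incompressible and $\chi(Y)<0$.
Let $r$ be a proper ray in $N^0$ which starts on a closed geodesic $c$ and goes out this end.
Then the inclusion of $Y$ is represented by a Lipschitz surface in $N$ which meets $r$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Straighten an ideal triangulation in the universal cover of $X$.
If $S$ is closed, use instead a triangulation with one vertex, and place one edge on a closed geodesic.
Fill in the triangles by $1$-Lipschitz images of their comparison triangles of curvature $-1/3$.
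The total angle at a finite vertex is at least $2\pi$, since a geodesic passes through it.
By the Ahlfors--Schwarz lemma, the map is $\sqrt3$-Lipschitz for the conformally equivalent hyperbolic metric.

(2) After a small perturbation of the metric, $c$ is simple and still contains the initial point of $r$.
The metric completion of the universal cover of $N\setminus c$ is a $\mathrm{CAT}(-1/3)$ space; see \cite{Som}.
For large $s$, the surface $Y\times\{s\}$, extended vertically into the cusps, misses $c$ and has intersection number $\pm1$ with $r$.
Straighten it in the completion as in (1).
Arbitrarily small perturbations of the result are homotopic to it in $N\setminus c$, by homotopies which keep neighborhoods of the punctures in the cusps.
They all meet $r$, and therefore so does the straightened surface.
\end{proof}

\subsection{Least area surfaces}
A faithful map sends no essential arc to an arc homotopic into $\partial X^0$, because peripheral subgroups are abelian.
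So the following applies to it.

\begin{theorem}[{\cite[\S\S 5--7]{FHS}}, \cite{JR}, {\cite[\S 5]{Wal}}]
\label{thm:least}
Suppose that $X^0$ is compact.
A faithful map $V\to X$ from a possibly disconnected surface is homotopic to a least area immersion, which has the following property.
If a lift to a covering space $N$ is homotopic to an embedding, then it is itself an embedding, isotopic to the given one.
The only exceptions are that a component may double cover a one-sided surface, and that two components may have the same image.
\end{theorem}

The exceptions will never occur.
In each application there is a homomorphism from the torsion-free group $\pi_1(N)$ to $\pi_1(S)$ which takes the groups of the components of $V$ isomorphically to those of distinct subsurfaces.
Subsurface groups are their own commensurators, and those of disjoint subsurfaces are not commensurable up to conjugation.

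\section{Gluing covering spaces}
\label{sec:gluing}
In this section $X$ is admissible and $X^0$ is compact.
We first show how to recognize the type of a parabolic curve.

\begin{lemma}
\label{lem:type}
Let $h:S\to X$ be faithful, $P$ a multicurve of parabolic curves, and $\gamma$ a component of $P$.
Let $\wt Y$ and $\wt Y'$ be components of the preimage of $S\setminus P$ in $\wt S$ which are adjacent along a lift of $\gamma$.
Represent $h$ on each of them, separately, by an equivariant map of pairs to the universal cover $\wt X^0$.
Suppose that the first map is an embedding and that the images are disjoint.
Then $\gamma$ is upper if and only if $\wt Y'$ lies below $\wt Y$.
\end{lemma}
\begin{proof}
In $K=S\times[-1,1]$, extend $(S\setminus P)\times\{0\}$ by vertical annuli to $\partial X_h^0$.
For these standard surfaces the statement is clear near $\gamma$.
The given maps differ from the standard ones by equivariant homotopies, which move points a bounded distance.
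So a point far from $\wt Y$ lies on the same side of both versions of $\wt Y$.
The surface $\wt Y'$ contains such points, since the two stabilizers meet in a cyclic group, which has infinite index in both.
\end{proof}

In particular, \emph{the type of $\gamma$ does not change when $h$ is restricted to a subsurface with parabolic boundary which contains $\gamma$ as a non-peripheral curve}.

\begin{lemma}
\label{lem:glue}
Let a faithful map $V\to X$ lift to two covering spaces $N_1$ and $N_2$, not necessarily connected.
Suppose that each lift is homotopic to an embedding, and that the exceptions of Theorem \ref{thm:least} do not occur.
Suppose that this embedding, extended vertically into the cusps, divides $N_i$ into a part $N_i^-$ below $V$ and a part $N_i^+$ above $V$.
Then $N_1^-\cup_V N_2^+$ is homeomorphic to a covering space of $X$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:least}, we may assume after isotopies that both embeddings are lifts of the same immersion.
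Then the metrics on $N_1^-$ and $N_2^+$ fit together along $V$.
The union is complete and maps to $X$ by a local isometry, so it is a covering space.
\end{proof}

\begin{proposition}
\label{prop:mixed}
Let $Q^+\sqcup Q^-$ be a multicurve of parabolic curves of $h:S\to X$.
Suppose that $h$ is faithful on $S\setminus Q^-$ with all curves of $Q^+$ upper, and faithful on $S\setminus Q^+$ with all curves of $Q^-$ lower.
Then $h$ is faithful.
\end{proposition}
\begin{proof}
Let $N_1$ and $N_2$ be the disjoint unions of the covering spaces of the components of $S\setminus Q^-$ and of $S\setminus Q^+$ respectively, and let $V=S\setminus(Q^+\cup Q^-)$.
We can embed $V$ parallel to the top of the compact part of $N_1$, and parallel to the bottom of that of $N_2$.
By Lemma \ref{lem:glue}, $h$ lifts to a homotopy equivalence from $S=(S\setminus Q^-)\cup_V(S\setminus Q^+)$ to a covering space of $X$.
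\end{proof}

\section{Targets of bounded geometry}
\label{sec:thick}
Let $\mathcal F$ be a family of admissible manifolds with $X^0$ compact.
We say that it has \emph{bounded geometry} if the injectivity radius on $X^0$ is uniformly bounded below, each derivative of the curvature is uniformly bounded, and the cusps extend to disjoint cusps $T\times(-1,\infty)$.
The aim of this section is the following.

\begin{proposition}
\label{prop:thick}
If $\mathcal F$ has bounded geometry, there is $k=k(S,\mathcal F)$ such that every $k$-faithful map from $S$ to a member of $\mathcal F$ is faithful.
\end{proposition}

\subsection{Limits}
\label{subsec:limits}
Any sequence $X_n\in\mathcal F$ with base points in $X_n^0$ has a subsequence converging to an admissible manifold $X_\infty$.
This means that there are embeddings $\phi_n$ into $X_n$ of compact sets exhausting $X_\infty$, which respect the cusps and converge smoothly to isometries.

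A map from a surface is \emph{$C$-bounded} if it is $C$-Lipschitz for the equilateral metric of a triangulation with at most $C$ triangles.
Consider a $k_0$-faithful Lipschitz surface, defined on a subsurface of $S$, in a member of $\mathcal F$ or in a limit.
For a small $\eta$ depending only on $\mathcal F$, its $\eta$-thin part is mapped into the cusps.
Each component of its $\eta$-thick part has a triangulation of bounded size.
Its image meets $X^0$, since its group is non-abelian.
Composing with the retraction onto $X^0$, we obtain a $C$-bounded map of this component, at distance at most $C$ from the original one.
We fix such a constant $C=C(S,\mathcal F)$.

In the next two lemmas, $Z$ is a subsurface of $S$, the map $g:Z\to X_\infty$ is faithful, and $p:N\to X_\infty$ is its covering space.

\begin{lemma}
\label{lem:degenerate}
Let $E=Y\times[0,\infty)$ be a degenerate end of $N^0$.
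\begin{enumerate}
\item The inclusion of $Y$ is homotopic to $C$-bounded maps $g_j$ into $p^{-1}(X_\infty^0)$ whose images go out $E$.
\item Suppose that $X_\infty^0$ is not compact.
After shrinking $E$ and changing its product structure, $p|_E$ is a level-preserving finite covering of a submanifold $F\times[0,\infty)$ of $X_\infty^0$.
\item Suppose that $X_\infty^0$ is compact.
Then $Y=Z$, both ends of $N^0$ are degenerate, and $\pi_1(Z)$ has finite index in every free subgroup of $\pi_1(X_\infty)$ containing it.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Lemma \ref{lem:lipschitz}(2), $Y$ is represented by Lipschitz surfaces through points arbitrarily far out in $E$.
Such a point lies in a thick component of the surface, which has bounded diameter.
The boundary curves of this component therefore lie in cusps adjacent to $E$, so they are peripheral in $Y$.
Thus the component is all of $Y$, and it gives $g_j$.

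(2) The image of $g_j$ has intersection number $\pm1$ with any proper line from $E$ to another end.
So it separates a connected neighborhood $E_j$ of infinity in $E$ from $K$.
We may assume that the $E_j$ decrease and have empty intersection.
A simply connected cusp whose interior meets $E_1$ would have its interior in every $E_j$, so there is none.

Fix a triangulation of $X_\infty^0$ of bounded geometry, and lift it.
Let $c_j$ be the sum of the positively oriented tetrahedra which lie in $E_1$ but not in $E_j$.
Modulo $\partial N^0$, the boundary of $c_j$ has at most $C'$ triangles, where $C'$ is independent of $j$.
Every tetrahedron of $X_\infty^0$ is the start of an embedded ray in the dual graph, and $p_*c_j$ vanishes far along this ray.
Hence all coefficients of $p_*c_j$ are at most $C'$.
Letting $j\to\infty$, we see that $p|_{E}$ is finite-to-one and proper.

So $E$ goes out an end of $X_\infty^0$.
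Let $U$ be a small connected neighborhood of this end with compact frontier.
A component of $p^{-1}(U)$ is a neighborhood of infinity in $E$ and covers $U$ finitely.
The image $G$ of $\pi_1(U)$ in $\pi_1(X_\infty)$ therefore contains $\pi_1(Y)$ with finite index.
The set $U$ lifts homeomorphically to a neighborhood of an end in the covering space corresponding to $G$.
By Theorem \ref{thm:tame} it contains a product neighborhood $F\times[0,\infty)$, and we take the preimage of this in $E$.

(3) By Thurston's hyperbolization theorem (or by geometrization, if there is no cusp), $X_\infty$ is bi-Lipschitz to a hyperbolic manifold of finite volume.
There $\pi_1(Z)$ is geometrically infinite, by the stability of quasi-geodesics.
So it is a virtual fiber group \cite{Can96}.
Such a group has no parabolic curves, and its limit set is the whole sphere.
The last assertion holds because a non-trivial finitely generated normal subgroup of a free group has finite index.
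\end{proof}

We choose $K$ so large that no closed geodesic meets a non-degenerate end.
We let $W\subset N$ be the union of $K$, the degenerate ends, and the cusps which are not simply connected.
We give it the path metric.

\begin{lemma}
\label{lem:qi}
The inclusion $\wt W\to\wt X_\infty$ is a quasi-isometric embedding.
\end{lemma}
\begin{proof}
Let $A\subset\wt W$ be the union of the lifts of the cusps of $W$ and of all geodesics with both endpoints in the limit set.
This set is quasi-convex.
The frontier of $\wt W$ lies in the union of $\wt K$ and the lifted cusps, hence within a bounded distance of $A$.
So $\wt W$ is quasi-convex.

It remains to bound, in terms of $d$, the path distance between frontier points $x,y$ at distance at most $d$.
This is clear if they lie in the same cusp, and it follows from cocompactness if $x$ is within a bounded distance of $\wt K$.
Suppose that they lie in different cusps.
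The geodesic joining the two centers leaves the cusp of $x$ at a point near $x$.
This point lies over $K$ or over a degenerate end, so a path from it to $x$ along the horosphere meets $\wt K$.
Thus $x$ is again near $\wt K$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:thick}}
We use induction on the number of curves in a pants decomposition of $S$.
Suppose that $h_n:S\to X_n$ is $n$-faithful but not faithful.
By induction, for large $n$ the map $h_n$ is faithful on $S\setminus Q$ for every non-empty multicurve $Q$ of parabolic curves.

A \emph{decomposition} of $h_n$ is a multicurve $P$ together with a representative which is $2C$-bounded on each component of $S\setminus P$ and sends the annuli around $P$ into $\partial X_n^0$.
One exists: take a maximal multicurve of parabolic curves, and apply Lemma \ref{lem:lipschitz}(1) to the complement.
The annulus around $\gamma\subset P$ lifts to the flat cylinder $A_\gamma$ which covers a boundary torus and has fundamental group generated by $\gamma$.
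The \emph{width} of $\gamma$ is the distance in $A_\gamma$ between the two boundary curves of this annulus.
We choose a decomposition whose total width is within $1$ of the infimum.

After passing to a subsequence and composing with homeomorphisms of $S$, the multicurve $P$ and the triangulations are independent of $n$, and each width either is bounded or tends to infinity.
Curves of the second kind are \emph{wide}.
We call the components of the complement of the wide curves \emph{clusters}.
After composing with Dehn twists, $h_n$ is uniformly Lipschitz on each cluster $Z$.
So we may assume that $h_n|_Z$ converges to a map $g:Z\to X_\infty$, where the limit is taken with base points on $Z$.
A loop killed by $g$ is killed by $h_n$ for all large $n$, so $g$ is faithful.
We use the notation $N$, $p$, $K$, $W$ of \S\ref{subsec:limits} for each cluster.

Let $\gamma$ be a wide curve adjacent to $Z$.
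The corresponding component of $\partial Z$ lies on a cylinder of $\partial N^0$, which is the limit of the cylinders $A_\gamma$.
We may assume that the other boundary curve of the annulus around $\gamma$ recedes toward a fixed end of this cylinder.
We say that the end of $N^0$ which contains it \emph{faces} $\gamma$.
The two boundary curves have opposite orientations in $A_\gamma$, so the two ends facing $\gamma$ are both upper or both lower.

We also note that, in the situation of Lemma \ref{lem:degenerate}(2), each embedded surface $\phi_n(F\times\{s\})$ is incompressible.
Indeed, the preimage in $Y$ of the boundary of a compressing disk would contain an essential simple loop killed by $h_n$.

\medskip
\noindent\emph{Case 1: no degenerate end faces a wide curve.}
Suppose first that there is a degenerate end and that $X_\infty^0$ is compact.
By Lemma \ref{lem:degenerate}(3) there is then no wide curve.
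So $h_n\simeq\phi_n\circ g$ is faithful, a contradiction.
We may therefore assume that all degenerate ends are as in Lemma \ref{lem:degenerate}(2).

We construct a space $W_n$ with a map to $X_n$.
For each cluster we take $K$, with the map $\phi_n\circ p$.
For each degenerate end $Y\times[0,\infty)$, the surface $Y$ covers $\phi_n(F\times\{0\})$.
It therefore embeds in the covering space $N_Y$ of $X_n$ with group $\pi_1(Y)$, and divides $N_Y^0$ into two parts with the same fundamental group.
Let $O$ be the part containing $Y\times[0,1]$, together with the cusps attached to it which do not meet $Y$.
We glue $O$ to $K$ along $Y$.

Each annulus of $K\cap\partial N^0$ determines a rank one cusp which covers a cusp of $X_n$.
We attach it along this annulus and along the adjacent half-infinite annuli of the sets $O$.
For the two sides of a wide curve $\gamma$ we use the single cusp $A_\gamma\times[0,\infty)$, with the positions prescribed by $h_n$.
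By the assumption of this case, the two attaching sets in $A_\gamma$ are disjoint, and their distance tends to infinity.
The result is a complete length space $W_n$ with $\pi_1(W_n)\cong\pi_1(S)$, and the map to $X_n$ induces $(h_n)_*$.

Fix $R>0$, and consider a shortest path of length at most $R$ in $\wt W_n$.
Away from the sets $K$, the map $W_n\to X_n$ is locally an isometry onto a convex set.
So if the path misses their preimages, its image is a geodesic.
Otherwise it lies over the $R$-neighborhood of some $K$.
As $n\to\infty$, every bounded neighborhood of $K$ in $W_n$ converges, together with its map to $X_n$, to the same neighborhood in $W$.
By Lemma \ref{lem:qi}, for large $n$ the image of the path is a quasi-geodesic with constants independent of $R$ and $n$.

Choose $R$ large.
The local-to-global principle for quasi-geodesics \cite[Ch.~3]{CDP} shows that $\wt W_n\to\wt X_n$ is a quasi-isometric embedding for large $n$.
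The kernel of $(h_n)_*$ then has bounded orbits in $\wt W_n$, so it is finite and hence trivial.
This is a contradiction.

\medskip
\noindent\emph{Case 2: a degenerate end $E=Y\times[0,\infty)$ of a cluster $Z$ faces a wide curve.}
Reversing the orientation of $S$ if necessary, we assume that $E$ is a lower end.
Let $Q^+\neq\emptyset$ consist of the wide curves faced by $E$.
Let $Q^-$ consist of the other non-peripheral curves of $S$ which bound $Y$.
All of these are parabolic curves of $h_n$ for large $n$.

Suppose that $Q^-=\emptyset$, so that $Y=Z$.
Replace $h_n|_Z$ by $\phi_n\circ p\circ g_j$, where $g_j$ is given by Lemma \ref{lem:degenerate}(1), and delete from $P$ the curves inside $Z$.
For fixed $j$ and large $n$ this is a decomposition of $h_n$.
Each component of $\partial Z$ on a wide curve has moved toward the other boundary curve of its annulus, by a distance which tends to infinity with $j$.
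So the total width has decreased by more than $1$, contrary to our choice.

Thus $Q^-\neq\emptyset$, and $h_n$ is faithful on $S\setminus Q^+$ and on $S\setminus Q^-$.
A component of $S\setminus Q^+$ contains $Y$ as a proper subsurface.
By Lemma \ref{lem:degenerate}(3), $X_\infty^0$ is not compact, and so $E$ covers a product $F\times[0,\infty)$.

Cut the clusters along $Q^-$.
Each resulting subsurface $Y'$ has a representative in the corresponding limit $X_\infty^0$, and we map it into $X_n^0$ by the corresponding $\phi_n$.
These representatives have bounded diameter.
Fix sufficiently many large, widely spaced values of $s$.
For each large $n$, one of the surfaces $\phi_n(F\times\{s\})$ misses all of these representatives.

Let $\gamma\subset Q^+\cup Q^-$, and let $Y'$ be the subsurface across $\gamma$ from $Y$.
We represent $\wt Y$ by a lift of $\phi_n(F\times\{s\})$, which is embedded.
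We represent the adjacent $\wt Y'$ by a lift of the representative just chosen, even if $Y'=Y$.
They are disjoint, and each has a boundary line on the horosphere of $\gamma$.
If $\gamma\subset Q^+$, the line of $\wt Y'$ recedes in the direction of $E$ as $n\to\infty$, so it lies below $\wt Y$.
If $\gamma\subset Q^-$, it either recedes in the opposite direction or stays near $K$, so it lies above $\wt Y$.
By Lemma \ref{lem:type}, the curves of $Q^+$ are upper in $S\setminus Q^-$, and those of $Q^-$ are lower in $S\setminus Q^+$.
By Proposition \ref{prop:mixed}, $h_n$ is faithful.
This contradiction completes the proof. \qed

\section{Hyperbolic targets}
\label{sec:filling}
In this section we prove the following.

\begin{theorem}
\label{thm:hyperbolic}
There is $k=k(S)$ such that every $k$-faithful map $f$ from $S$ to a hyperbolic 3-manifold $M$ of finite volume, sending $\partial S$ into the cusps, is faithful.
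\end{theorem}

\subsection{Drilling}
\label{subsec:drilling}
Fix a Margulis constant.
Fix $\mu>0$ so small that a $k_0$-faithful Lipschitz surface in $M$ sends its $\mu$-thin part into the Margulis thin part, and sends each boundary circle of it to a loop of length less than $1$.
Choose $D=D(S)$ with the following two properties for every Lipschitz surface defined on a subsurface of $S$.
Through each point there is an essential loop whose image has length at most $D$.
The group of each $\mu$-thick component, based at any of its points, is generated by such loops.

There is a universal constant $\sigma$ with the following property \cite[\S 2.5]{Bow95}.
In a simply connected complete manifold with curvature in $[-2,-1/2]$, take the union of all geodesics with endpoints in a closed set $\Lambda$ of at least two points and of some horoballs centered in $\Lambda$.
Then the convex hull of this union lies in its $\sigma$-neighborhood.
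We put $D_1=D+\sigma+1$.

Let $L\subset M$ be the union of the closed geodesics of length less than $\epsilon$.
The Margulis tube of a component of $L$ has the metric
\[
dr^2+\sinh^2 r\,d\theta^2+\cosh^2 r\,dz^2\qquad(0\le r\le R),
\]
and $R\to\infty$ uniformly as $\epsilon\to0$ \cite{BM}.
Fix a smooth function $\chi$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$.
We replace $\sinh r$ and $\cosh r$ by
\[
\tfrac12\bigl(e^r\mp\chi(r-R+D_1)e^{-r}\bigr),
\]
and let $r$ range over $(-\infty,R]$.
This gives a complete metric on $X=M\setminus L$ with curvature $-1+O(e^{-2(R-D_1)})$.
It agrees with the metric of $M$ down to depth $D_1$ in each tube.
We fix $\epsilon=\epsilon(S)$ so small that $R\ge D_1+10$ and that the curvature lies in $[-2,-1/2]$.

We truncate the new cusps at depth $D_1+2$ and the old cusps at depth $1$.
As $M$ varies, the manifolds $X$ form a family $\mathcal F$ of bounded geometry which depends only on $S$.
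We let $k\ge k_0$ be given by Proposition \ref{prop:thick}, and we assume that $f$ is $k$-faithful.

A \emph{push-off} of $f$ is a map $h:S\to X$ which is homotopic to $f$ in $M$, with $\partial S$ kept in the cusps of $M$.
Its kernel is contained in that of $f$.
Hence \emph{every push-off is faithful}.

\begin{lemma}
There exists a push-off of $f$.
\end{lemma}
\begin{proof}
Cut $S$ along a maximal multicurve which is parabolic in $M$, and represent the pieces by Lipschitz surfaces.
A $\mu$-thick component has non-abelian image, so it enters a tube to depth at most $D$.
Thus only thin annuli can meet $L$, and each of these lies in a tube.
Project its two boundary circles radially to the torus $r=2$.
They have length less than $1$ there, and their classes differ by a multiple of the meridian, which has length $2\pi\sinh2$.
So the classes are equal, and the annulus can be homotoped off $L$ relative to its boundary.
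\end{proof}

\subsection{Stacks}
An \emph{$L$-curve} of a push-off $h$ is a parabolic curve $\gamma$ which is homotopic into a boundary torus $T$ around $L$.
Let $m$ be the meridian of $T$.
Since $f_*(\gamma)\ne1$, the classes $m$ and $h_*(\gamma)$ are independent.
Arrange that $h$ sends an annulus around $\gamma$ into $T$.
For $j\in\mathbb{Z}$, we change $h$ on this annulus by adding $m^j$ to its spanning arc.
The result $h_j$ is again a push-off, obtained by \emph{spinning} $j$ times along $\gamma$.

\begin{definition}
A \emph{stack} is a connected covering space $N$ of $X$ such that $N^0$ is the union of product ends and of a compact part $K$, where $K$ is the exterior of a link in the interior of $S\times[-1,1]$ and the following hold.
\begin{itemize}
\item The surfaces $S\times\{\pm1\}$ represent push-offs $h^{\pm}$.
\item $K\cap\partial N^0$ consists of $\partial S\times[-1,1]$, the tori around the link, annuli in $S\times\{1\}$ around the upper curves of $h^+$, and annuli in $S\times\{-1\}$ around the lower curves of $h^-$.
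\item Each torus around the link covers a torus around $L$, and its meridian is sent to the meridian.
\end{itemize}
\end{definition}

For any push-off $h$, the space $X_h$ is a stack with empty link.
The quotient of the fundamental group of a stack by its meridians is $\pi_1(S)$, and the induced homomorphism to $\pi_1(M)$ is $f_*$.

\begin{lemma}
\label{lem:stack}
Let $N$ be a stack and $\gamma$ an upper $L$-curve of $h^+$.
Suppose that spinning $h^+$ once along $\gamma$, in one of the two directions, gives a push-off $h'$ for which $\gamma$ is lower.
Then there is a stack $N'$ with top $h'$ and bottom $h^-$, whose link has one more component, parallel to $\gamma$.
We have $\pi_1(N)\subset\pi_1(N')$, and this inclusion induces an isomorphism of the quotients by the meridians.
\end{lemma}
\begin{proof}
The maps $h^+$ and $h'$ agree on $V=S\setminus\gamma$.
We embed $V$ parallel to the top of $K$ in $N$, and parallel to the bottom of the compact part of $X_{h'}$, and apply Lemma \ref{lem:glue}.
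The new compact part is obtained by placing $S\times[-1,1]$ on top of $K$ and gluing along $V$ only.
The two annuli around $\gamma$ form a torus.
Their spanning arcs form its meridian, which is sent to $m^{\pm1}$ by the definition of $h'$.
\end{proof}

There is a symmetric statement at the bottom of a stack.
We say that an $L$-curve $\gamma$ of $h$ is \emph{unwrapped} if its type for $h_1$ or for $h_{-1}$ differs from its type for $h$.
The corresponding spin is called a \emph{flip}.

\begin{lemma}
\label{lem:spin}
Let $\gamma$ be an $L$-curve of a push-off $h$.
\begin{enumerate}
\item For some $j$, the types of $\gamma$ for $h_j$ and $h_{j+1}$ differ.
\item If a parabolic curve $\delta$ of $h$ crosses $\gamma$ essentially, then $\gamma$ is unwrapped.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A least area map of $S\setminus\gamma$ lifts to an embedding in every $X_{h_j}$.
Its two boundary curves at $\gamma$ lift to curves $a$ and $m^j(a')$ in the cylinder $\wt T/\langle h_*(\gamma)\rangle$, where $a$ and $a'$ do not depend on $j$.
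By Lemma \ref{lem:type}, the type of $\gamma$ is determined by the side of $a$ on which $m^j(a')$ lies.
As $j\to\pm\infty$, these curves go out the two different ends of the cylinder.

(2) Take $j$ as in (1).
Lemma \ref{lem:stack} gives a stack $N$ whose link is a copy of $\gamma$, and whose top and bottom are $h_j$ and $h_{j+1}$ in some order.
For $i=j$ and $i=j+1$ we have a splitting
\[
\pi_1(N)=(h_i)_*\pi_1(S)*_{\langle\gamma\rangle}\langle\gamma,m\rangle .
\]
The map $h$ lifts to $N$, and $h(\delta)$ is homotopic into $\partial N^0$.
So $h_*(\delta)$ is conjugate into a factor of one of these two splittings.

Put $\delta$ in minimal position with $\gamma$.
Then $h_*(\delta)$ is conjugate to a word $a_1m^{\pm i}a_2m^{\pm i}\cdots a_lm^{\pm i}$, where $l\ge1$ is the number of crossings and $a_1,\dots,a_l$ lie in $(h_i)_*\pi_1(S)\setminus\langle\gamma\rangle$.
If $i\ne0$, this word is cyclically reduced, so it is not conjugate into a factor.
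Therefore $j=0$ or $j+1=0$.
\end{proof}

We call a push-off \emph{good} if all of its $L$-curves are unwrapped.

\begin{lemma}
\label{lem:good}
There exists a good push-off, and any flip of a good push-off is good.
\end{lemma}
\begin{proof}
Let $h'$ be obtained from $h$ by spinning along $\gamma$.
The $L$-curves disjoint from $\gamma$ and different from it are the same for $h$ and $h'$.
By the remark after Lemma \ref{lem:type}, their types, and whether they are unwrapped, depend only on the restriction to $S\setminus\gamma$, which has not changed.
The $L$-curves of $h'$ which cross $\gamma$ are unwrapped by Lemma \ref{lem:spin}(2).
This proves the second statement.

If $\gamma$ is not unwrapped for $h$, we can choose $h'$ by Lemma \ref{lem:spin}(1) so that it becomes unwrapped.
This decreases the finite number of $L$-curves which are not unwrapped, and the first statement follows.
\end{proof}

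\subsection{Proof of Theorem \ref{thm:hyperbolic}}
Start with $N_0=X_h$, where $h$ is good.
By Lemmas \ref{lem:stack} and \ref{lem:good}, we can replace any boundary annulus lying over $L$ by a torus, and obtain a stack whose top and bottom are good.
The other annuli and tori persist, with the same subgroups.
Treating the annuli in the order in which they appear, we obtain a finite or infinite sequence of stacks $N_i$.
Let $G\subset\pi_1(X)$ be the increasing union of their fundamental groups.
The quotient of $G$ by all the meridians is $\pi_1(S)$.

The drilled Margulis tubes lift to disjoint horoballs in $\wt X$.
Let $\mathcal B$ be the set of those which have non-trivial stabilizer in $G$.
By construction, each such stabilizer is the group of a torus of some $N_i$.
So it has rank two and contains the meridian.

Let $B$ be one of the horoballs not in $\mathcal B$.
We claim that the axis of an element of $G$ enters $B$ to depth at most $D$.
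The axis projects to a closed geodesic in some $N_i$, and $B$ embeds in $N_i^0$.
Suppose that the geodesic contains a point at depth greater than $D$.
The ray from this point toward the center of $B$ goes out an end of $N_i^0$.
By Lemma \ref{lem:lipschitz}(2), it meets a faithful Lipschitz surface defined on a subsurface of $S$.
So there is an essential loop of length at most $D$ based on the ray.
This loop lies in the simply connected set $B$, which is a contradiction.

Let $\mathcal C\subset\wt X$ be the closed convex hull of the axes of $G$ and the horoballs of $\mathcal B$.
The axes are dense among the geodesics with endpoints in the limit set.
So $\mathcal C$ enters the horoballs not in $\mathcal B$ to depth at most $D+\sigma<D_1$, and there the metric has not been changed.
Each horoball of $\mathcal B$ projects in $\mathcal C/G$ to a finite cover of a drilled tube, to which the meridian lifts.
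We replace it by the corresponding finite cover of the original hyperbolic tube.

The result is a complete length space with fundamental group $\pi_1(S)$.
It has a map to $M$ which induces $f_*$ and which is locally an isometry onto a convex set.
Every non-trivial element of its fundamental group is represented by a geodesic loop, whose image is a geodesic loop in $M$ and hence is essential.
Therefore $f$ is faithful. \qed

\section{General 3-manifolds}
\label{sec:general}
We use the theorem of Hass \cite{Has}: an unfaithful map from a closed oriented surface to a closed oriented Seifert manifold kills an essential simple loop.

\begin{lemma}
\label{lem:seifert}
Let $M$ be a compact Seifert manifold with incompressible boundary.
Every $k_0$-faithful map $f:(S,\partial S)\to(M,\partial M)$ is faithful.
\end{lemma}
\begin{proof}
Suppose not, and double $S$ and $M$ along their boundaries when these are non-empty.
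By the theorem of Hass, the resulting map kills an essential simple loop, which we put in minimal position with $\partial S$.
Since the double of $M$ retracts onto $M$, this loop cannot lie in one copy of $S$.
By the normal form theorem for graphs of groups, one of the arcs into which $\partial S$ cuts it has image homotopic into $\partial M$.
This arc is simple and essential, contrary to \S\ref{subsec:curves}.
\end{proof}

\begin{theorem}
\label{thm:main}
For each $g\ge2$ there is $k=k(g)$ with the following property.
Let $S$ be a closed orientable surface of genus $g$, and let $f:S\to M$ be a map to any orientable 3-manifold.
If the kernel of $f_*:\pi_1(S)\to\pi_1(M)$ is non-trivial, then it contains a non-trivial element represented by a loop with at most $k$ self-intersections.
\end{theorem}
\begin{proof}
Let $k\ge k_0$ be at least the constants of Theorem \ref{thm:hyperbolic} for $S$ and for its finitely many types of subsurfaces.
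Suppose that $f$ is $k$-faithful but not faithful.
We may replace $M$ by a compact submanifold which contains $f(S)$ and a null-homotopy of an element of the kernel, and cap off boundary spheres.

The preimages of essential spheres and disks are simple loops killed by $f$, hence are trivial in $S$.
So the image of $f_*$ is conjugate into a free factor, which is not cyclic.
Thus we may assume that $M$ is irreducible with incompressible boundary.
After doubling, we may also assume that it is closed.
By the geometrization theorem \cite{MT}, a family of incompressible tori cuts $M$ into Seifert manifolds and hyperbolic manifolds of finite volume.
If the family is empty, we contradict Lemma \ref{lem:seifert} or Theorem \ref{thm:hyperbolic}.

Otherwise, homotope $f$ so that the preimage of the tori has the least number of components.
These are essential curves, and the spanning arc of an annulus between two of them is not homotopic into the boundary of its piece of $M$.
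On every other complementary component $f$ is faithful, by Lemma \ref{lem:seifert} and Theorem \ref{thm:hyperbolic}.
No essential arc in such a component is homotopic into the boundary of its piece, since two non-commuting loops would then have commuting images.
By the normal form theorem $f$ is faithful, which is a contradiction.
\end{proof}

Up to homeomorphisms of $S$, there are only finitely many loops with at most $k$ double points.
Indeed, such a loop is determined by a ribbon graph with at most $k$ vertices and by the surfaces attached to its boundary.
We let $w_1,\dots,w_r\in\pi_1(S)$ represent the homotopically non-trivial ones.

\begin{corollary}
\label{cor:virtual}
A closed orientable surface $S$ of genus $g\ge2$ has a finite cover $q:S'\to S$ with the following property.
For every unfaithful map $f$ from $S$ to an orientable 3-manifold, $f\circ q$ kills an essential simple closed curve of $S'$.
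\end{corollary}
\begin{proof}
By Scott's theorem \cite{Sco}, each $w_i$ lifts to a simple closed curve in a finite cover.
Let $S'$ be a finite characteristic cover which covers all of these.
For every automorphism $\varphi$ of $\pi_1(S)$, a power of $\varphi(w_i)$ is represented by a simple closed curve of $S'$.
By Theorem \ref{thm:main}, $f$ kills some $\varphi(w_i)$.
\end{proof}

\section{$\PSLC$-representations}
Applying Theorem \ref{thm:main} to $M=\mathbb{H}^3/\rho(\pi_1(S))$, we obtain the following.

\begin{corollary}
\label{cor:rep}
Let $S$ be a closed orientable surface of genus $g\ge2$, and let $\rho:\pi_1(S)\to\PSLC$ have discrete torsion-free image.
Then $\rho$ is faithful if and only if $\rho(\varphi(w_i))\ne1$ for $i=1,\dots,r$ and for all automorphisms $\varphi$ of $\pi_1(S)$.
\end{corollary}

Thus, among discrete torsion-free representations, the unfaithful ones are cut out by finitely many mapping class group orbits of subvarieties.
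On the domain of the parametrization of \cite{Kab}, each of these is given by rational equations in the eigenvalue and twist parameters.
By Louder's examples \cite{Lou}, discreteness cannot be dropped.
For representations which are not assumed to be discrete, the corresponding question is whether linear growth of the lengths of simple closed curves forces a representation to be quasi-Fuchsian (see \cite{Rem}).
Our argument uses the quotient manifold throughout, and does not answer this question.

\end{document}
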